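\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,framed,fullpage,hyperref}

\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\freg}{f_{\mathrm{reg}}}
\newcommand{\Flin}{\mathcal F_{\mathrm{lin}}}
\newcommand{\Fmon}{\mathcal F_{\mathrm{mon}}}
\newcommand{\T}{\mathcal T}
\newcommand{\CAP}{\mathsf{Cap}}
\newcommand{\PEEL}{\mathsf{Peel}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{Tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{informaltheorem}{Theorem}
\renewcommand{\theinformaltheorem}{\Alph{informaltheorem}}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}

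\title{Distribution-Free Single-Index Regression\\ in Polynomial Time and with Nearly Linear Sample Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random design regression when the regression function is an unknown nondecreasing function of an unknown linear form. The covariates may have any distribution on $\R^d$, the link may be discontinuous, and the response is only required to have a bounded conditional second moment. We construct a polynomial-time estimator that reaches excess risk $\eps$ from $d\cdot\mathrm{polylog}(d)\cdot\mathrm{poly}(1/\eps)$ observations. Earlier efficient estimators for this model need a Lipschitz link and norm bounds, or assumptions on the design. Our dependence on the dimension is optimal up to logarithmic factors, and to our knowledge it is new even for a step link. Indeed, the same estimator learns halfspaces under Massart noise, without a margin, from a sample of nearly linear size. The estimator is built from least squares fits with capped leverage. A long sequence of adaptively chosen fits has to be computed from the same responses. We make this possible by maintaining the hat matrices with small total movement and observing only noisy increments of the fitted values.

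\medskip
\textbf{MSC2020 Subject Classifications:} 62G08; 62J12; 68Q32.
\end{abstract}

\section{Introduction}

In regression with random design, the statistician observes $n$ independent copies $(X_i,Y_i)$ of a pair $(X,Y)\in\R^d\times\R$ with unknown law, and looks for a function $g$ with small \emph{risk} $R(g)=\E(g(X)-Y)^2$. The risk is smallest at the regression function $\freg(x)=\E[Y|X=x]$. Most guarantees for this problem restrict the law of $X$. Mourtada, Va\v{s}kevi\v{c}ius and Zhivotovskiy \cite{mvz} showed that no such restriction is needed to compete with the class $\Flin$ of linear functions. Their estimators are non-linear, and they require one condition on the response, which they also prove to be necessary.

\begin{assumption}\label{ass}
There is $m>0$ such that $\E[Y^2|X=x]\le m^2$ for every $x\in\R^d$.
\end{assumption}

Under this assumption, truncated least squares runs in polynomial time and has expected excess risk of order $m^2d/n$ \cite[Theorem 1]{mvz}. The main result of \cite{mvz} goes much further, since it covers every VC-subgraph class. However, its estimator searches through a net of size exponential in $d$. This leaves open which non-linear classes can be learned \emph{efficiently} in the same generality.

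A natural first candidate is the class of \emph{monotone single-index} functions,
\[
\Fmon=\big\{x\mapsto\varphi(\ip wx):\ w\in\R^d,\ \varphi:\R\to\R\text{ nondecreasing}\big\}.
\]
It contains linear and truncated linear functions, the logistic and probit models, rectified linear units, and halfspaces with random label noise. Known efficient estimators for $\Fmon$ under general designs \cite{kalai,isotron,kkks} have guarantees that degrade polynomially with the Lipschitz constant of $\varphi$, the norm of $w$ and the radius of the covariates. In a distribution-free setting none of these is bounded. The link may then vary at many different scales, while a least squares fit only sees the largest one. We are led to the following question.

\begin{framed}
\noindent Can a monotone single-index regression function be learned in polynomial time, with no assumption on the covariates, the index or the link? If so, can the sample size be nearly proportional to the dimension, as it is for linear regression?
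\end{framed}

Our main result answers both parts positively.

\begin{informaltheorem}[Informal]\label{thm:A}
Suppose that Assumption~\ref{ass} holds and $\freg\in\Fmon$. There is a polynomial-time estimator $\wh g$ such that $R(\wh g)-R(\freg)\le\eps m^2$ with probability at least $1-\delta$, as soon as
\[
n\gtrsim \frac{d\log^7(2d/\eps)}{\eps^{10}}\,\log(2/\delta).
\]
\end{informaltheorem}

The theorem follows from a property of our estimator that holds for every distribution. This property has two further consequences. The first concerns halfspaces with Massart noise, where an adversary chooses the probability of flipping each label subject to an upper bound. The best dependence on $d$ that an efficient learner can achieve in this model, without a margin, is raised as a question in \cite{dz}.

\begin{informaltheorem}[Informal]\label{thm:B}
With $n\gtrsim d\log^7(2d/\eps)/\eps^{10}$ observations, the same construction gives the following guarantees in expectation. Under Massart noise of level $\nu$ and for any law of $X$, the sign of $\wh g$ has misclassification error at most $\nu+\eps$. For any distribution satisfying Assumption~\ref{ass}, the risk of $\wh g$ exceeds that of the best linear predictor by at most $\eps m^2$.
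\end{informaltheorem}

These bounds are sharp only in the dimension. We do not expect the exponent of $\eps$ to be optimal, and the factor $\log(2/\delta)$ multiplies $d$ rather than being added to it as in \cite{mvz}.

\subsection{Summary of contributions and structure of the paper}
\begin{itemize}
\item Section~\ref{sec:known} recalls what is known, and explains why the factor $d$ and a modelling assumption are both needed.
\item Section~\ref{sec:balanced} shows that a predictor which passes a family of scale-free linear tests is close to any monotone single-index regression function. The bound does not depend on the dimension.
\item Section~\ref{sec:fixed} contains the main construction. For a fixed design, it finds such a predictor in polynomial time from a nearly linear number of responses.
\item Section~\ref{sec:random} passes to random design and proves Theorems~\ref{thm:A} and~\ref{thm:B}.
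\item Section~\ref{sec:deferred} contains the deferred proofs.
\end{itemize}

\subsection{Related work}

\paragraph{Single-index models.}
Estimation with an unknown monotone link has a long history in econometrics and statistics; see \cite{cosslett,bdj}. The estimators studied there solve non-convex problems. Kalai \cite{kalai} gave a polynomial-time method based on boosting, and the Isotron algorithms \cite{isotron,kkks} combine isotonic regression with perceptron updates. More recent work \cite{ggks,hty} obtains guarantees for misspecified models through multicalibration \cite{hkrr} and related notions. These algorithmic results use Lipschitz links and norm or moment bounds. Our tests are a weighted, scale-free form of multicalibration, and our outer loop is the usual one for that notion.

\paragraph{Noisy halfspaces.}
Blum, Frieze, Kannan and Vempala \cite{bfkv} learned halfspaces under random label noise and any design, by combining the perceptron with outlier removal; see also \cite{dv}. Massart noise was handled in \cite{dgt,ckmy}. Forster transforms then removed the dependence of the sample size on the bit size of the data \cite{dkt,dtk}. To our knowledge, all these methods use a higher power of $d$ than the first. Under a margin assumption, efficient learners with nearly optimal dependence on the margin were found in \cite{dz,ckst}.

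\paragraph{Distribution-free regression.}
The guarantees in expectation for linear classes \cite{fw,mvz} rest on the fact that leverage scores sum to at most $d$. We use the same fact to control both the number of down-weighted points and the movement of the hat matrix. The predictor of \cite{mvz} was recently used in \cite{tlsj} to treat linear models with responses of infinite variance.

\paragraph{Reuse of data.}
Differential privacy protects against overfitting in adaptive analyses \cite{dfhprr}. Our Lemma~\ref{lem:reuse} is a version of this principle, proved through the posterior distribution in the spirit of \cite{jung}. We also use the binary tree mechanism \cite{dnpr,css} and a separate budget for each observation \cite{fz}. Privacy serves only as a tool for the analysis.

\subsection{Notation}
We write $\one$ for the all-ones vector, $\one_I$ for the indicator vector of a set $I$, and $e_i$ for the canonical basis vectors. The norms $\|\cdot\|_p$ on $\R^n$ are not normalized, $\|\cdot\|_F$ is the Frobenius norm, and $\sign(0)=1$. The symbol $\lesssim$ hides absolute constants. Points of $\R^d$ are in \emph{general position} if no $d+1$ of them lie on an affine hyperplane.

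Running times refer to rational inputs and are polynomial in their total bit size. Sample sizes never depend on the bit size, and the statistical guarantees hold for arbitrary real inputs. Drawing a standard Gaussian variable counts as one operation.

\section{Distribution-free single-index regression: known results}\label{sec:known}

\paragraph{Statistical benchmarks.}
For one fixed nondecreasing link, the functions $\varphi(\ip w\cdot)$ form a VC-subgraph class of dimension $O(d)$. Thus \cite[Theorem 3]{mvz} gives excess risk of order $m^2(d\log(n/d)+\log(1/\delta))/n$, in exponential time. No estimator can use much fewer than $d$ observations. To see this, let $X$ be uniform on $e_1,\dots,e_d$ and let $Y=\ip wX$, with $w$ uniform on $\{-m,m\}^d$. A new point is absent from the sample with probability at least $1-n/d$. The expected excess risk of any estimator is therefore at least $m^2(1-n/d)$.

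\paragraph{Computational barriers.}
One might hope to compete with the best element of $\Fmon$ for every distribution, as is possible for $\Flin$. For $Y\in\{-1,1\}$, such a guarantee would turn a halfspace with error $\alpha$ into a classifier with error at most $4\alpha+\eps$. This is not possible in polynomial time under lattice assumptions \cite{tiegel}. Some restriction on $\freg$, as in Theorem~\ref{thm:A}, is therefore to be expected. There is also evidence that efficient learners of noisy halfspaces need a quadratic dependence on $1/\eps$ \cite{ddkwz}.

\section{Scale-free linear tests}\label{sec:balanced}

Fix points $x_1,\dots,x_n\in\R^d$ and a vector $\eta\in\R^n$ of mean responses. We call the level sets of a vector of predictions $\mu\in\R^n$ its \emph{cells}.

\begin{definition}
Let $\omega\in[0,1]^n$ be a vector of weights. The pair $(\mu,\omega)$ is \emph{$\rho$-balanced for $\eta$} if, for every cell $I$ of $\mu$ and every affine function $f$,
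\begin{equation}\label{eq:balanced}
\Big|\sum_{i\in I}\omega_i(\eta_i-\mu_i)f(x_i)\Big|\le\rho\sum_{i\in I}\omega_i|f(x_i)|.
\end{equation}
\end{definition}

The right-hand side measures $f$ within the cell, so no bound on its coefficients is involved. The weights let us ignore a few points or reduce their influence. The next lemma shows that \eqref{eq:balanced} is all we need.

\begin{lemma}\label{lem:structure}
Let $(\mu,\omega)$ be $\rho$-balanced for $\eta$.
\begin{enumerate}
\item If there is an affine $t$ such that $\eta_i<\eta_j$ implies $t(x_i)<t(x_j)$, then $\sum_i\omega_i|\eta_i-\mu_i|\le8\rho n$.
\item For every affine $f$, we have $\sum_i\omega_i(\eta_i-\mu_i)^2\le\sum_i\omega_i(\eta_i-f(x_i))^2+\rho^2n$.
\item If there is an affine $t$ such that $t(x_i)\eta_i>0$ and $|\eta_i|\ge1-2\nu$ for all $i$, then $\sum_i\omega_i\eta_i\sign(\mu_i)\ge(1-2\nu-2\rho)\sum_i\omega_i$.
\end{enumerate}
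\end{lemma}

\begin{proof}
It suffices to treat one cell $I$, on which $\mu$ takes the value $a$.

For the first claim, split $I$ into $I_+=\{\eta_i>a+2\rho\}$, $I_-=\{\eta_i<a-2\rho\}$ and the rest $I_0$. There is an affine $f$ with
\[
f(x_i)\ge1\text{ on }I_+,\qquad f(x_i)\le-1\text{ on }I_-,\qquad|f(x_i)|\le1\text{ on }I_0.
\]
Indeed, if $I_-$ or $I_+$ is empty, take $f=1$ or $f=-1$ respectively. Otherwise take the increasing affine function of $t$ that maps $\max_{I_-}t(x_i)$ to $-1$ and $\min_{I_+}t(x_i)$ to $1$. For this $f$, inequality \eqref{eq:balanced} gives
\[
\sum_{i\in I_+\cup I_-}\omega_i\big(|\eta_i-a|-\rho\big)|f(x_i)|\le\sum_{i\in I_0}\omega_i\big(|\eta_i-a|+\rho\big)|f(x_i)|\le3\rho|I|.
\]
Each term on the left is at least $\omega_i|\eta_i-a|/2$. Adding the contribution of $I_0$, we obtain $\sum_I\omega_i|\eta_i-a|\le6\rho|I|+2\rho|I|$.

For the second claim, put $u_i=f(x_i)-a$. Then $(\eta_i-a)^2-(\eta_i-f(x_i))^2=2(\eta_i-a)u_i-u_i^2$. By \eqref{eq:balanced}, the weighted sum of these terms is at most $\sum_I\omega_i(2\rho|u_i|-u_i^2)\le\rho^2|I|$.

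For the third claim, assume that $\omega$ does not vanish on $I$. We have $(\eta_i-a)t(x_i)\ge(1-2\nu-|a|)|t(x_i)|$, so \eqref{eq:balanced} with $f=t$ yields $|a|\ge1-2\nu-\rho$. With the constant $f=\sign(a)$, it yields $\sum_I\omega_i\eta_i\sign(a)\ge(|a|-\rho)\sum_I\omega_i$.
\end{proof}

\section{An efficient estimator for fixed design}\label{sec:fixed}

\subsection{Warm-up: a single set of weights}

For $\omega\in[0,1]^n$, let
\[
V(\omega)=\big\{(\omega_if(x_i))_{i\le n}:\ f\text{ affine}\big\},
\]
and let $H(\omega)$ be the orthogonal projection of $\R^n$ onto this space. This is the hat matrix of a weighted design. Its diagonal entries, the \emph{leverages}, sum to $\dim V(\omega)\le d+1$. If all of them are at most $\tau$, then every $v\in V(\omega)$ satisfies $\|v\|_\infty\le\sqrt\tau\|v\|_2$. Since $\|v\|_2^2\le\|v\|_\infty\|v\|_1$, it follows that
\begin{equation}\label{eq:spread}
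\|v\|_2\le\sqrt\tau\,\|v\|_1 .
\end{equation}

Suppose that $\omega$ is supported on a cell with value $a$. A violation of \eqref{eq:balanced} is then a vector $v\in V(\omega)$ with $\ip{\eta-a\one}v>\rho\|v\|_1$. For responses $y$ with mean $\eta$, the error made in replacing $\eta$ by $y$ is at most $\|H(\omega)(y-\eta)\|_\infty\|v\|_1$. With unit noise, each coordinate of $H(\omega)(y-\eta)$ has variance at most $\tau$. So when the leverages are of order $d/n$, a linear program can find a violation from a nearly linear number of responses.

The difficulty is that $v$ may be concentrated on about $n/d$ points. We then make progress on these points only, and must discard them to see the next scale. This may happen $d$ times, each time with new weights. Fresh responses for each round would cost $d^2$ observations in total. If the responses are reused, the weights depend on the noise and the variance bound above no longer applies. The construction below resolves this.

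\subsection{The general construction}

Let $D=d+1$ and $\ell=\lceil\log_2(n+1)\rceil$. Fix $\gamma\le1/10$ such that $1/\gamma$ is an integer and
\begin{equation}\label{eq:n}
n\ge C_0\,D\,\ell^7/\gamma^{10},
\end{equation}
where $C_0$ is a large absolute constant.

\begin{theorem}\label{thm:fixed}
Let $x_1,\dots,x_n$ be in general position. Let $Y_1,\dots,Y_n$ be independent, with $\E Y_i=\eta_i$ and $\E Y_i^2\le1$. Under \eqref{eq:n}, the procedure below runs in polynomial time and returns $\mu\in[-1,1]^n$ and $\omega\in[0,1]^n$. With probability at least $1-1/n$, the pair $(\mu,\omega)$ is $7\gamma$-balanced for $\eta$, and at most $3\gamma n$ weights are smaller than one.
\end{theorem}

No assumption is made on $\eta$ here. To describe the procedure, set
\[
\theta=\frac1{8\ell},\quad n_0=\frac{\gamma^2n}3,\quad\tau_j=\frac{4\ell D}{n_0(1-\theta)^{3j}},\quad\tau=2\tau_0,\quad\Lambda=\frac{73\tau\ell^2}\gamma,\quad\sigma=\frac\gamma{16\ell^{3/2}},\quad E=\frac3{\gamma^3}.
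\]
Note that $\tau_j\le\tau$ for $j\le\ell$. The operation $\CAP(\omega,\tau_j)$ repeatedly picks the first index whose leverage exceeds $\tau_j$ and multiplies its weight by $1-\theta$, until no such index is left.

For an integer $s\ge1$, let $s^-$ be obtained by erasing the lowest nonzero binary digit of $s$, and let $j(s)$ be the number of nonzero digits of $s$. The \emph{ancestors} of $t$ are $t,t^-,(t^-)^-,\dots,0$. An integer $t\le n$ has at most $\ell$ nonzero ancestors.

\begin{framed}
\noindent\textbf{The estimator of Theorem~\ref{thm:fixed}}

\medskip\noindent Let $y_i$ be $Y_i$ truncated to $[-1/\gamma,1/\gamma]$, and let $p=0\in\R^n$. Run at most $E$ \emph{epochs} of the following form.
\begin{itemize}
\item Round $p$ to the nearest multiples of $\gamma$ to obtain $\mu$. Call $\PEEL(I,a)$ for each cell $I$ of $\mu$, where $a$ is its value. Add up the outputs to obtain $(h,A,\omega)$.
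\item If $\sum_iA_i\le\gamma n$ or this is the last epoch, return $(\mu,\omega)$. Otherwise replace $p$ by $p+\gamma h/2$, truncated to $[-1,1]^n$.
\end{itemize}

\noindent\textbf{The subroutine $\PEEL(I,a)$.} Start from $h=A=c=0\in\R^n$ and an empty list of discarded indices. Let $t$ denote the current length of the list. Repeat the following steps.
\begin{enumerate}
\item If $|I|-t<n_0$, return $(h,A,0)$.
\item Visit, in increasing order, each ancestor $s$ of $t$ that has not been visited yet.

If $s=0$, let $\omega^0=\CAP(\one_I,\tau_0)$ and $M^0=H(\omega^0)$. If $s\ge1$, take $\omega^{s^-}$, set to zero the weights of the indices in positions $s^-+1,\dots,s$ of the list, and apply $\CAP(\cdot,\tau_{j(s)})$. Call the result $\omega^s$, and let $M^s=H(\omega^s)-H(\omega^{s^-})$.

In both cases, draw a fresh standard Gaussian vector $g^s$ and compute
\[
z^s=M^s(y-a\one)+\sigma g^s .
\]
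Add $\|M^se_i\|_2^2$ to $c_i$ for every $i$.
\item Let $z$ be the sum of $z^s$ over all ancestors $s$ of $t$, rounded to the nearest multiples of $\gamma$. Maximize $\ip zv$ over $v\in V(\omega^t)$ with $\|v\|_1\le1$. If the maximum is at most $4\gamma$, return $(h,A,\omega^t)$.
\item Rescale the maximizer so that $\|v\|_\infty=1$. Add $v_i$ to $h_i$ and $|v_i|$ to $A_i$ for every $i$. Append to the list each index not yet in it with $A_i\ge1$ or $c_i>\Lambda$.
\end{enumerate}
\end{framed}

The weights $\omega^t$ vanish on the discarded indices. Hence step 4 discards at least one new index, and at all times $|h_i|\le A_i<2$.

The sum in step 3 telescopes to the least squares fit $H(\omega^t)(y-a\one)$ plus a small noise. The responses enter only through the vectors $z^s$, which we call the \emph{releases}. The counter $c_i$ records how much they expose $y_i$. The leverage cap is the coherence-reducing reweighting of \cite{clmmps}. Arranging the releases along binary expansions is the tree mechanism of \cite{dnpr,css}. Letting the cap grow with the depth is reminiscent of expander pruning \cite{sw}. The point of the combination is that the increments $M^s$ have a total squared Frobenius norm that is nearly linear in $d$, however many rounds are played.

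We now state the three lemmas behind the theorem. Their proofs are deferred to Section~\ref{sec:deferred}. The first says that few weights need to change when few points are discarded.

\begin{lemma}\label{lem:weights}
In any call $\PEEL(I,a)$, every $\CAP$ operation ends in polynomial time. For each visited $s$, the leverages of $\omega^s$ are at most $\tau$, and at most $s+n_0$ indices of $I$ have weight smaller than one. For $s\ge1$,
\[
\|M^s\|_F^2\le72\,\tau\ell\,(s-s^-).
\]
\end{lemma}

The second lemma bounds the exposure of each response. It also shows that few points are discarded because of their exposure.

\begin{lemma}\label{lem:exposure}
At the end of any call $\PEEL(I,a)$, we have $c_i\le2\Lambda$ for all $i$, and at most $\gamma|I|$ indices satisfy $c_i>\Lambda$.
\end{lemma}

The third lemma shows that lightly exposed responses behave almost as if they were fresh.

\begin{lemma}\label{lem:reuse}
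Let $y_1,\dots,y_n\in[-1/\gamma,1/\gamma]$ be independent with $\E y_i^2\le1$, and assume \eqref{eq:n}. Let $\T$ be a sequence, of bounded length, of vectors $z_k=M_k(y-a_k\one)+\sigma g_k$. Here the $g_k$ are fresh standard Gaussian vectors, and $(M_k,a_k)$ is a function of $z_1,\dots,z_{k-1}$. Suppose that, for every $i$ and every outcome,
\[
\frac1{\sigma^2}\sum_k\|M_ke_i\|_2^2\le\beta\le\frac{\gamma^2}{10^4\ell}.
\]
\begin{enumerate}
\item If $u\in\R^n$ is a function of $\T$, then with probability at least $1-n^{-3}$,
\[
|\ip{y-\E y}u|\le\frac\gamma2\|u\|_1+\frac{4\sqrt\ell}\gamma\|u\|_2 .
\]
\item For fixed $y$, replacing $y_i$ by $0$ changes the law of $\T$ by at most $\sqrt\beta\,|y_i|/2$ in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $\bar\eta=\E y$ and $\xi=y-\bar\eta$. Since $\E Y_i^2\le1$, we have $|\bar\eta_i|\le1$ and $|\bar\eta_i-\eta_i|\le\gamma$. The bound on the running time follows from Lemma~\ref{lem:weights}, because there are at most $n^2$ releases and step 3 is a linear program.

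\paragraph{The good event.}
Each index belongs to one cell in each epoch. By Lemma~\ref{lem:exposure}, the total exposure of any index is thus bounded by
\[
\beta=\frac{2E\Lambda}{\sigma^2}\lesssim\frac{\tau\ell^5}{\gamma^6},\qquad\text{where}\quad\tau=\frac{24\ell D}{\gamma^2n}\le\frac{24\gamma^8}{C_0\ell^6}.
\]
For $C_0$ large enough, this gives
\begin{equation}\label{eq:params}
\beta\le\frac{\gamma^2}{10^4\ell},\qquad\tau\le\frac{\gamma^4}{64\ell},\qquad\gamma n\ge\frac{128\ell}{\gamma^4}.
\end{equation}
We apply Lemma~\ref{lem:reuse} to two families of vectors. The first consists of the vector $h$ of each epoch. The second contains, for each cell $I$ of the final epoch with value $a$, a maximizer $v_a$ of $\ip{\bar\eta-a\one}v$ over $v\in V(\omega\one_I)$ with $\|v\|_1\le1$. Setting unused vectors to zero, we get a list of at most $E+3/\gamma$ functions of the releases. With probability at least $1-1/n$, the conclusion of the lemma holds for all of them, and all coordinates of all the $g^s$ are at most $4\sqrt\ell$ in absolute value. We work on this event.

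In step 3, the noise and the rounding each contribute at most $\gamma/2$ to a coordinate of $z$. Since $H(\omega^t)v=v$ for $v\in V(\omega^t)$, we obtain
\begin{equation}\label{eq:release}
|\ip zv-\ip{y-a\one}v|\le\gamma\|v\|_1\qquad\text{for all }v\in V(\omega^t).
\end{equation}

\paragraph{The progress step.}
Consider an epoch with $S=\sum_iA_i>\gamma n$. By \eqref{eq:release}, each vector used in step 4 satisfies $\ip{y-a\one}v\ge3\gamma\|v\|_1$. Summing over rounds and cells gives $\ip{y-\mu}h\ge3\gamma S$. Moreover $\|h\|_1\le S$ and $\|h\|_2^2\le2S$. Lemma~\ref{lem:reuse} and \eqref{eq:params} therefore yield $|\ip\xi h|\le\gamma S$. As $\|p-\mu\|_\infty\le\gamma/2$, it follows that $\ip{\bar\eta-p}h\ge\gamma S$. Hence
\[
\|p+\gamma h/2-\bar\eta\|_2^2\le\|p-\bar\eta\|_2^2-\gamma^2S+\gamma^2S/2<\|p-\bar\eta\|_2^2-\gamma^3n/2 .
\]
Truncation to $[-1,1]^n$ does not increase the distance to $\bar\eta$, and the initial squared distance is at most $n$. So there are fewer than $2/\gamma^3$ such epochs, and the final epoch has $\sum_iA_i\le\gamma n$.

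\paragraph{The final epoch.}
At most $\gamma n$ indices have $A_i\ge1$. By Lemma~\ref{lem:exposure}, at most $\gamma n$ indices have $c_i>\Lambda$. By Lemma~\ref{lem:weights}, or by the test in step 1, each of the at most $3/\gamma$ cells contains at most $n_0$ further indices of weight smaller than one. The total is at most $3\gamma n$.

It remains to check \eqref{eq:balanced}. This is trivial in a cell where the weights vanish. In any other cell, $\PEEL$ returned in step 3, so $\ip{y-a\one}{v_a}\le5\gamma$ by \eqref{eq:release}. Lemma~\ref{lem:reuse}, together with \eqref{eq:spread} and \eqref{eq:params}, gives $|\ip\xi{v_a}|\le\gamma$. Thus $\ip{\bar\eta-a\one}v\le6\gamma\|v\|_1$ for all $v\in V(\omega\one_I)$. Replacing $\bar\eta$ by $\eta$ costs at most $\gamma\|v\|_1$. Applying the result to $v$ and $-v$ completes the proof.
\end{proof}

\section{Guarantees for random design}\label{sec:random}

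\subsection{Bounds in expectation}

We say that $(X,Y)$ is a \emph{halfspace with Massart noise of level $\nu<1/2$} if $Y\in\{-1,1\}$ and, for some $(w,b)$ and all $x$, the conditional probability that $Y\ne\sign(\ip wx-b)$ given $X=x$ is at most $\nu$.

\begin{theorem}\label{thm:expect}
Let $n\ge2$ and $\gamma_n=(d\log^7n/n)^{1/10}$. There is a randomized estimator $\wh g$, depending on $m$ and with values in $[-m,m]$, such that $\wh g(x)$ can be computed in polynomial time. It has the following properties under Assumption~\ref{ass}, for a new observation $(X,Y)$.
\begin{enumerate}
\item $\displaystyle\E|\wh g(X)-\freg(X)|\lesssim m\gamma_n+\inf_{g\in\Fmon}\ \sup_x|g(x)-\freg(x)|$.
\item $\displaystyle\E R(\wh g)-\inf_{f\in\Flin}R(f)\lesssim m^2\gamma_n$.
\item For a halfspace with Massart noise of level $\nu$, and with $m=1$, we have $\P(\sign\wh g(X)\ne Y)-\nu\lesssim\gamma_n$.
\end{enumerate}
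\end{theorem}

The last two statements are Theorem~\ref{thm:B}. The estimator needs neither $\nu$ nor any information about the link. To apply Theorem~\ref{thm:fixed}, we first move the points into general position.

\begin{lemma}\label{lem:perturb}
Let $x_1,\dots,x_n\in\R^d$ and $\gamma\ge1/n$, and put $x_i'=x_i+r\,(i,i^2,\dots,i^d)$. The following hold for all sufficiently small $r>0$.
\begin{enumerate}
\item The points $x_i'$ are in general position.
\item For every $w$ there is $w'$ such that $\ip w{x_i}<\ip w{x_j}$ implies $\ip{w'}{x_i'}<\ip{w'}{x_j'}$.
\item For every affine $f$ with $\max_i|f(x_i)|\le\sqrt n$, there is an affine $f'$ with $\max_i|f'(x_i')-f(x_i)|\le\gamma$.
\end{enumerate}
For rational points of total bit size $b$, one may take $r=2^{-\mathrm{poly}(b)}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:expect}]
By scaling, we may assume that $m=1$. Let $\gamma\le1/10$ be the smallest reciprocal of an integer satisfying \eqref{eq:n}, so that $\gamma\lesssim\gamma_n$. If there is none, then $\gamma_n\gtrsim1$ and $\wh g=0$ suffices.

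\paragraph{The estimator.}
Drop one observation. To predict at $x$, insert the pair $(x,0)$ among the other $n-1$ observations, at a uniformly random position $J$. Perturb the covariates as in Lemma~\ref{lem:perturb}, run the procedure of Theorem~\ref{thm:fixed}, and return $\wh g(x)=\mu_J$. The position and the Gaussian vectors are drawn once, so that $\wh g$ is a function of $x$.

\paragraph{Reduction to fixed design.}
Take $x=X$, and compare this run with the one in which the new pair is $(X,Y)$. By the second part of Lemma~\ref{lem:reuse} and \eqref{eq:params}, the joint law of the covariates, of $J$ and of $\mu$ changes by at most $\sqrt\beta\,\E|Y|/2\le\gamma$ in total variation. In the second run, the $n$ pairs are i.i.d.\ and independent of $J$. Write $\eta_i=\freg(X_i)$ for these pairs. For any loss $L:[-1,1]^2\to[0,4]$, we conclude that
\begin{equation}\label{eq:transfer}
\E L\big(\wh g(X),\freg(X)\big)\le\E\Big[\frac1n\sum_{i=1}^nL(\mu_i,\eta_i)\Big]+4\gamma,
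\end{equation}
where $\mu$ is the output of the second run. Conditionally on the covariates, Theorem~\ref{thm:fixed} applies to this run. Its failure event contributes at most $4/n\le4\gamma$, so we assume that its conclusion holds. In particular, $\sum_i(1-\omega_i)\le3\gamma n$.

\paragraph{The three losses.}
Let $g\in\Fmon$ and $\alpha=\sup_x|g(x)-\freg(x)|$. The pair $(\mu,\omega)$ is $(7\gamma+\alpha)$-balanced for the vector $(g(X_i))_i$. By Lemma~\ref{lem:perturb}, this vector satisfies the first hypothesis of Lemma~\ref{lem:structure} at the perturbed points. Hence
\[
\frac1n\sum_i|\mu_i-\eta_i|\le8(7\gamma+\alpha)+\alpha+6\gamma,
\]
and \eqref{eq:transfer} gives the first claim.

Next, let $f$ be the affine least squares fit of $\eta$ at the original points. Then $\sum_if(X_i)^2\le n$ and $\sum_i(\eta_i-f(X_i))^2\le n$. Apply the second part of Lemma~\ref{lem:structure} to the function $f'$ given by Lemma~\ref{lem:perturb}. This yields
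\[
\frac1n\sum_i(\mu_i-\eta_i)^2\le\frac1n\sum_i(f(X_i)-\eta_i)^2+3\gamma+49\gamma^2+12\gamma .
\]
The expectation of the first term on the right is at most $\inf_{f\in\Flin}\E(f(X)-\freg(X))^2$. The second claim follows from \eqref{eq:transfer} and the identity $R(g)-R(\freg)=\E(g(X)-\freg(X))^2$.

Finally, in the Massart model $|\eta_i|\ge1-2\nu$, and $\eta_i$ has the sign of the target halfspace. By Lemma~\ref{lem:perturb}, some affine function strictly separates the two signs at the perturbed points. The third part of Lemma~\ref{lem:structure} gives $n^{-1}\sum_i\eta_i\sign(\mu_i)\ge1-2\nu-20\gamma$. We conclude by \eqref{eq:transfer} with $L(\mu,\eta)=(1-\eta\sign(\mu))/2$.
\end{proof}

\subsection{Bounds in deviation}

When $\freg\in\Fmon$, the excess risk is non-negative. The obstacle to high-probability bounds identified in \cite[Section 4]{mvz} then disappears, and we obtain the formal version of Theorem~\ref{thm:A}.

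\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $\eps,\delta\in(0,1)$ and
\[
n\ge C\,d\,\eps^{-10}\log^7(2d/\eps)\log(2/\delta).
\]
There is a polynomial-time estimator $\wh g$, depending on $\eps$, $\delta$ and $m$, such that for every distribution satisfying Assumption~\ref{ass} and $\freg\in\Fmon$,
\[
\P\big(R(\wh g)-R(\freg)\le\eps m^2\big)\ge1-\delta .
\]
\end{theorem}

\begin{proof}
Assume that $m=1$. Compute $K=\lceil\log_2(2/\delta)\rceil$ independent copies $\wh g_1,\dots,\wh g_K$ of the estimator of Theorem~\ref{thm:expect}, each from $O(d\eps^{-10}\log^7(2d/\eps))$ observations. Both $\wh g_k$ and $\freg$ are bounded by one, so
\[
\E R(\wh g_k)-R(\freg)\le2\,\E|\wh g_k(X)-\freg(X)|\le\eps/4 .
\]
By Markov's inequality, with probability at least $1-\delta/2$ some copy has excess risk at most $\eps/2$.

The variable $\wh g_k(X)^2-2\wh g_k(X)Y$ has mean $R(\wh g_k)-\E Y^2$ and variance at most $9$. With $N$ observations, the median-of-means estimator of a mean has error at most $\sqrt{32\,\mathrm{Var}\cdot\log(1/\delta')/N}$ with probability at least $1-\delta'$ \cite[Theorem 2]{lm}. So $O(\eps^{-2}\log(2K/\delta))$ further observations suffice to estimate all $K$ means within $\eps/4$, with probability at least $1-\delta/2$. Return the copy with the smallest estimate.
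\end{proof}

\section{Deferred proofs}\label{sec:deferred}

\subsection{Proof of Lemma~\ref{lem:weights}}

The leverage of the index $i$ is
\[
H_{ii}(\omega)=\max_f\ \frac{\omega_i^2f(x_i)^2}{\sum_k\omega_k^2f(x_k)^2},
\]
where $f$ ranges over affine functions for which the denominator is nonzero. Two facts follow. Lowering a weight does not decrease the other leverages. Multiplying $\omega_i$ by $1-\theta$ multiplies its own leverage by at least $(1-\theta)^2$. Consequently, at every moment of a call $\CAP(\cdot,\tau_j)$, each index already reduced by this call has leverage at least $(1-\theta)^2\tau_j\ge3\tau_0/4$.

\paragraph{Termination.}
The leverages sum to at most $D$, so one call reduces at most $4D/(3\tau_0)=n_0/(3\ell)$ distinct indices. The weights $\omega^s$ result from at most $\ell+1\le2\ell$ calls. Hence at most $s+2n_0/3$ indices of $I$ have weight smaller than one, at any moment of their computation. Since $|I|-s\ge n_0$, at least $n_0/3\ge D$ indices keep weight one.

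Put $b_i=(x_i,1)\in\R^D$. Let $\lambda_*$ be the smallest eigenvalue of $\sum_{i\in B}b_ib_i^{\mathsf T}$ over all sets $B$ of $D$ indices. It is positive by general position. The leverage of $i$ is at most $\omega_i^2\|b_i\|_2^2/\lambda_*$, so this index is only reduced while $\omega_i^2>\tau_0\lambda_*/\|b_i\|_2^2$. For rational points, $\log(1/\lambda_*)$ is polynomial in the bit size. Each call therefore ends after polynomially many reductions, and the leverages of $\omega^s$ are at most $\tau_{j(s)}\le\tau$.

\paragraph{Few weights change.}
Let $s\ge1$, $k=s-s^-$ and $j=j(s^-)=j(s)-1$. Compare the leverages of $\omega^{s^-}$, which are at most $\tau_j$, with those of $\omega^s$.
\begin{itemize}
\item Each of the $k$ newly discarded indices loses at most $\tau_j$.
\item Each index reduced by $\CAP$ ends with leverage at least $(1-\theta)^2\tau_{j+1}\ge(1+\theta)\tau_j$, and so gains at least $\theta\tau_j$.
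\item The other leverages do not decrease.
\end{itemize}
The sum of the leverages is the dimension of $V(\omega)$, which does not increase. Thus at most $k/\theta$ indices are reduced. The set $B$ on which $\omega^s$ and $\omega^{s^-}$ differ has size at most $k(1+8\ell)\le9\ell k$.

\paragraph{The hat matrix moves little.}
Let $\omega$ be either $\omega^s$ or $\omega^{s^-}$, and write $H=H(\omega)$. Let $Q$ be the projection onto $V(\omega\one_{B^c})$; this matrix is the same for both choices. For $v\in V(\omega)$, the vector $Qv$ is $v$ with its coordinates in $B$ set to zero. Summing $\|Qv\|_2^2$ over an orthonormal basis of $V(\omega)$ gives $\tr(HQ)=\tr H-\sum_{i\in B}H_{ii}$. Since $\tr Q\le\tr H$,
\[
\|H-Q\|_F^2=\tr H+\tr Q-2\tr(HQ)\le2\sum_{i\in B}H_{ii}\le2\tau|B| .
\]
By the triangle inequality, $\|M^s\|_F^2\le8\tau|B|\le72\tau\ell k$. \qed

\subsection{Proof of Lemma~\ref{lem:exposure}}

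The intervals $(s^-,s]$ are dyadic. They have at most $\ell$ different lengths, and those of equal length are disjoint. Hence $\sum_{1\le s\le|I|}(s-s^-)\le\ell|I|$. By Lemma~\ref{lem:weights},
\[
\sum_ic_i=\sum_{s\text{ visited}}\|M^s\|_F^2\le\tau|I|+72\tau\ell^2|I|\le\gamma\Lambda|I| .
\]
This proves the second claim.

For the first claim, note that $\|H(\omega)e_i\|_2^2=H_{ii}(\omega)$. One visit therefore adds at most $4\tau$ to $c_i$, and one round of steps 1 to 4 adds at most $4\tau\ell$. An index that is not in the list at the start of a round has $c_i\le\Lambda$ at that time. So $c_i\le\Lambda+4\tau\ell$ up to the moment when $i$ is discarded, say in position $q$ of the list. The following round, in which $t\ge q$, adds at most $4\tau\ell$.

If $s\le t\le t'$ and $s$ is an ancestor of $t'$, then $s$ is an ancestor of $t$. Hence every $s$ visited in a later round exceeds $q$, and $\omega^s_i=0$. Such a visit adds to $c_i$ only if $s^-<q$, that is, if $q\in(s^-,s]$. There are at most $\ell$ such $s$. Altogether, $c_i\le\Lambda+12\tau\ell\le2\Lambda$. \qed

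\subsection{Proof of Lemma~\ref{lem:reuse}}

Write $\xi=y-\E y$, and let
\[
\beta_i=\frac1{\sigma^2}\sum_k\|M_ke_i\|_2^2,\qquad N_i=\frac1\sigma\sum_k\ip{M_ke_i}{g_k}.
\]
The variable $N_i$ is a sum of conditionally Gaussian martingale increments, with total conditional variance $\beta_i\le\beta$. Therefore $\P(|N_i|>4\sqrt{\beta\ell})\le2e^{-8\ell}\le2n^{-8}$.

\paragraph{The posterior of one response.}
Given $y$, the density of $\T$ is proportional to
\[
\prod_k\exp\Big(-\frac{\|z_k-M_k(y-a_k\one)\|_2^2}{2\sigma^2}\Big).
\]
Fix $\T$ and the other responses $y_{-i}$, and view this as a function of the value $s$ of $y_i$. It is proportional to $e^{\psi(s)}$, where $\psi(s)=B_is-\beta_is^2/2$. The coefficient $B_i$ is a function of $(\T,y_{-i})$, and substituting the definition of $z_k$ shows that $B_i=\beta_iy_i+N_i$.

Let $\mathcal B_i=\{|B_i|>\gamma/24\}$. Since $\beta/\gamma+4\sqrt{\beta\ell}\le\gamma/24$, we have $\P(\mathcal B_i)\le2n^{-8}$. Outside this event, $|\psi(s)|\le\gamma|s|/20\le1/20$ for $|s|\le1/\gamma$. Let $y_i'$ be an independent copy of $y_i$, and let $\E'$ denote expectation over it. By Bayes' formula, outside $\mathcal B_i$,
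\[
\big|\E[\xi_i|\T,y_{-i}]\big|=\frac{\big|\E'(y_i'-\E y_i)(e^{\psi(y_i')}-1)\big|}{\E'e^{\psi(y_i')}}\le\frac\gamma5\,\E'|y_i'-\E y_i|\,|y_i'|\le\frac\gamma5 .
\]

\paragraph{A martingale bound.}
Let $m_i=\E[\xi_i|\T,y_1,\dots,y_{i-1}]$. As $|\xi_i|\le2/\gamma$, the tower property gives
\[
|m_i|\le\frac\gamma5+\frac2\gamma\,\P(\mathcal B_i|\T,y_1,\dots,y_{i-1}).
\]
By Markov's inequality, the last probability exceeds $\gamma^2/8$ with probability at most $16\gamma^{-2}n^{-8}\le2n^{-7}$. So with probability at least $1-2n^{-6}$, we have $|m_i|\le\gamma/2$ for all $i$.

Conditionally on $\T$, the vector $u$ is fixed and the terms $u_i(\xi_i-m_i)$ are martingale differences. The $i$-th one ranges over an interval of length $2|u_i|/\gamma$. By the Azuma--Hoeffding inequality, their sum exceeds $4\sqrt\ell\|u\|_2/\gamma$ in absolute value with probability at most $2e^{-8\ell}$. This proves the first claim.

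For the second claim, the chain rule bounds the Kullback--Leibler divergence between the two laws by $\beta y_i^2/2$. Pinsker's inequality concludes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:perturb}}

For any $d+1$ indices, the determinant of the vectors $(x_i',1)$ is a polynomial in $r$. Its coefficient of $r^d$ is, up to sign, a nonzero Vandermonde determinant. It thus has no root in some interval $(0,r_0)$, which gives the first claim.

As $w$ varies, only finitely many sets of pairs $\{(i,j):\ip w{x_i}<\ip w{x_j}\}$ occur. For each of them, fix $w'$ with $\ip{w'}{x_j-x_i}\ge1$ on all its pairs. These differences remain positive after a small perturbation, which gives the second claim.

For the third claim, let $f'$ be the affine function with the smallest coefficient vector among those that agree with $f$ at $x_1,\dots,x_n$. The norm of this vector is at most $n$ times the operator norm of the pseudo-inverse of the matrix with rows $(x_i,1)$. This bound does not depend on $f$.

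For rational points, three quantities are bounded by $2^{\mathrm{poly}(b)}$: the inverse of any nonzero root of the polynomials above, the norm of a smallest solution of a feasible linear system, and the norm of the pseudo-inverse \cite[Chapters 3 and 10]{schrijver}. The claim about $r$ follows. \qed

\end{document}
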